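\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}

\newcommand{\R}{\mathbb R}
\newcommand{\Sch}{\mathcal S}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\step}[1]{\begin{flushleft}\underline{\textbf{#1}}\end{flushleft}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The Landau equation beyond the Fisher information threshold]{Global smooth solutions of the homogeneous Landau equation beyond the Fisher information threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

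\begin{abstract}
We consider the homogeneous Landau equation in $\R^d$ with a very soft potential $|v-w|^\gamma$. The monotonicity of the Fisher information gives a subcritical bound only when $\gamma>-4$, and blow-up had not been excluded for any $\gamma<-4$ in any dimension. We prove that smooth solutions are global, for data of any size and without symmetry, whenever $\gamma\le-2$ and $d\ge C_0\gamma^4$, where $C_0$ is an absolute constant. The main new estimate is a maximum principle for a Morrey norm. It uses neither the entropy nor the Fisher information, and it holds for kernels that are merely measurable. Combined with a De Giorgi iteration, it also gives global classical solutions for a class of measure data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Landau equation describes the relaxation of a system of particles under grazing collisions. In the spatially homogeneous case, the velocity distribution $f=f(t,v)\ge0$, $v\in\R^d$, solves
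\begin{equation}\label{eq:landau}
\partial_tf=\nabla\cdot\int_{\R^d}a(v-w)\{f(w)\nabla f(v)-f(v)\nabla f(w)\}\dd w,\qquad a(z)=\alpha(|z|)\big(|z|^2{\rm Id}-z\otimes z\big).
\end{equation}
The standard kernels are the power laws $\alpha(r)=r^\gamma$. The potential is called very soft when $\gamma<-2$, and $\gamma=-d$ is the Coulomb case. Since $\nabla\cdot a=-(d-1)\alpha(|z|)z$, the equation has the divergence form
\begin{equation}\label{eq:div}
\partial_tf=\nabla\cdot\big(A[f]\nabla f-b[f]f\big),\qquad A[f]=a*f,\qquad b[f]=(\nabla\cdot a)*f.
\end{equation}
For a power law with $\gamma>-d$ it also has the non-divergence form
\begin{equation}\label{eq:nondiv}
\partial_tf=A[f]:\nabla^2f+c[f]f,\qquad c[f]=-\nabla\cdot b[f]=(d-1)(d+\gamma)\,|\cdot|^\gamma*f.
\end{equation}

Mass, momentum and energy are conserved, and the entropy decreases. These bounds keep solutions bounded when $-2\le\gamma\le0$ \cite{Wu,Silvestre}. For very soft potentials they are too weak to control the reaction term in \eqref{eq:nondiv}, and the available regularity criteria ask for a bound in $L^p$ with
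\begin{equation}\label{eq:critical}
p>\frac{d}{d+\gamma+2},
\end{equation}
or for a condition with the same scaling \cite{Silvestre,GG19,ABDL}. Whether solutions stay bounded in the range $-d\le\gamma<-2$ has been a central question about \eqref{eq:landau}; see \cite{SilvestreSurvey,GG22}.

In dimension three, Guillen and Silvestre \cite{GS} answered this question by proving that the Fisher information $\int|\nabla f|^2/f$ is non-increasing. Their theorem has since been extended to rough data \cite{GGL,Ji}, has led to $L^\infty$ bounds that depend only on macroscopic quantities \cite{Xu}, and has a counterpart for the Boltzmann equation \cite{ISV}. The monotonicity persists in dimension $d$ for $|\gamma|$ up to order $\sqrt d$ \cite{JiGamma,ISV,Villani}.

The consequences for regularity do not extend as far. By Sobolev's inequality the Fisher information controls the $L^{d/(d-2)}$ norm, and this exponent satisfies \eqref{eq:critical} if and only if $\gamma>-4$. Accordingly, the regularity theory that Villani builds on the Fisher information in \cite{Villani} is set in the region $\gamma\ge-4$. Below this threshold the Fisher information is supercritical, just as the entropy is below $\gamma=-2$. To our knowledge, no global regularity result for general large data is known for any $\gamma<-4$, in any dimension. The closest result appears to be that of Gualdani and Guillen \cite{GG22}. It treats part of the very soft range for an isotropic model of \eqref{eq:landau}, through Hardy's inequality.

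The aim of this paper is to cross the threshold. We show that for every very soft potential, however singular, there is no blow-up once the dimension is large enough.

\subsection{Main Results}
We write $\brak v=(1+|v|^2)^{1/2}$, we let $\Sch$ be the Schwartz class on $\R^d$, and we set $f(S)=\int_Sf\dd v$. For a non-negative function or measure $f$ and for $0<\lambda\le d$, the Morrey norm is
\[
\norm f_{\M^\lambda}=\sup_{x\in\R^d,\ R>0}R^{-\lambda}f(B_R(x)).
\]
In this scale the critical exponent corresponding to \eqref{eq:critical} is $\lambda=|\gamma|-2$, while the Fisher information controls $\lambda=2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $\gamma\le-2$, $d\ge C_0\gamma^4$ and $\alpha(r)=r^\gamma$. For every non-negative $f_{in}\in\Sch$, equation \eqref{eq:landau} has a unique non-negative solution $f\in C^1([0,\infty);\Sch)$ with $f(0)=f_{in}$. It satisfies
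\begin{equation}\label{eq:main1}
\norm{f(t)}_{\M^{4\gamma^2}}\le16\,\norm{f_{in}}_{\M^{4\gamma^2}}\qquad\text{for all }t\ge0.
\end{equation}
If $f_{in}$ has mass one, then also
\begin{equation}\label{eq:main2}
\norm{f(t)}_{L^\infty}\le C\big(t^{-d/2}+t^{|\gamma|d/4}\big)\qquad\text{for all }t>0,
\end{equation}
where $C$ depends only on $d$, $\gamma$, and upper bounds for $\norm{f_{in}}_{\M^{4\gamma^2}}$ and $\int\brak v^{|\gamma|d}f_{in}\dd v$.
\end{theorem}

These estimates do not depend on the smoothness of $f_{in}$, so they extend to rough data.

\begin{corollary}\label{cor:rough}
Let $\gamma$, $d$ and $\alpha$ be as in Theorem \ref{thm:main}. Let $\mu$ be a probability measure on $\R^d$ with $\norm\mu_{\M^{4\gamma^2}}<\infty$ and $\int\brak v^{|\gamma|d}\dd\mu<\infty$. Then \eqref{eq:nondiv} has a classical solution $f\ge0$ on $(0,\infty)\times\R^d$ which is $C^1$ in $t$, is smooth in $v$, satisfies \eqref{eq:main2}, and converges weakly to $\mu$ as $t\to0^+$.
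\end{corollary}

The Morrey condition holds for all $L^p$ densities with $p\ge d/(d-4\gamma^2)$, and also for many singular measures.

Both statements rest on the following a priori estimate. It requires no smoothness of the kernel, only that for some $k\ge2$ and $\Lambda\ge1$,
\begin{equation}\label{eq:kernel}
0<\alpha(s)\le\Lambda\,\alpha(r)\max\{1,(r/s)^k\}\qquad\text{for all }r,s>0.
\end{equation}
For example, \eqref{eq:kernel} holds for any measurable $\alpha$ with $r^\gamma\le\alpha(r)\le\Lambda r^\gamma$ and $-k\le\gamma\le0$. In contrast, the criterion of \cite{GS} is a bound on $r\alpha'/\alpha$.

\begin{theorem}\label{thm:morrey}
For each $\Lambda\ge1$ there is a constant $C_1(\Lambda)$ with the following property. Let $k\ge2$, $n\ge2k^2$ and $d\ge C_1(\Lambda)n^2$, and let $\alpha$ be measurable and satisfy \eqref{eq:kernel}. Then every non-negative solution $f\in C^1([0,T];\Sch)$ of \eqref{eq:landau} satisfies
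\[
\norm{f(t)}_{\M^{2n}}\le16\,\norm{f(0)}_{\M^{2n}}\qquad\text{for }0\le t\le T.
\]
\end{theorem}

The proof tests the equation against functions $g(|v|^2)$. The resulting identity is the classical one behind Povzner-type moment estimates \cite{Povzner,DV}. It consists of a drift term of size $d$, by which particles of different energies approach each other, and a diffusion term of size one. Thus a concentrated cluster of particles is heated by the particles around it.

No single test function can detect this effect, because a cluster may be arbitrarily close to a Maxwellian, and then the two terms cancel. We therefore use a sequence of test functions $g_j$, which agree with the collision invariant $1-|v|^2$ on larger and larger balls. We compare the corresponding moments, at all centers and scales, with a slowly decreasing sequence of barriers. Suppose the barrier is first touched at the index $j$. The inequality for $j-1$ then shows that there is little mass where $g_j$ is cut off. The inequality for $j+1$ shows that a comparable amount of mass does lie outside the cluster. In high dimension, the heating produced by the latter outweighs the error produced by the former.

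First-contact arguments for the Landau equation appear in \cite{Silvestre}, and in \cite{GG16}, where they are applied to the mass of balls for radial solutions. The coupled family of barriers seems to be new.

The result has clear limits. The constant $C_0$ can be computed, but it is large and we have not tried to optimize it. The range $|\gamma|\lesssim d^{1/4}$ is smaller than the range in which the Fisher information is known to be monotone. In particular, the Coulomb case $\gamma=-d$ in dimensions $d\ge5$ remains open. We do not claim uniqueness in Corollary \ref{cor:rough}.

\subsection{Outline of the Paper}
Section \ref{sec:prelim} contains the weak formulation, bounds on the coefficients, and the local theory in the Schwartz class. In Section \ref{sec:morrey} we prove Theorem \ref{thm:morrey}. In Section \ref{sec:smoothing} we turn a Morrey bound into an $L^\infty$ bound. In Section \ref{sec:global} we deduce Theorem \ref{thm:main} and Corollary \ref{cor:rough}.

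\section{Preliminaries}\label{sec:prelim}

Throughout, we abbreviate $E=|v|^2$, $E_*=|w|^2$, $f=f(v)$ and $f_*=f(w)$. Inside an integral, $\alpha$ stands for $\alpha(|v-w|)$. We also write $|v\wedge w|^2=|v|^2|w|^2-(v\cdot w)^2$, so that
\[
|v\wedge w|^2\le\min\{EE_*,\ E|v-w|^2\}.
\]

Let $\alpha$ satisfy \eqref{eq:kernel} with $k<d$, and let $f\in C^1([0,T];\Sch)$ be a non-negative solution. The formula for $\nabla\cdot a$ holds in the sense of distributions, as one sees by approximating $\alpha$ with smooth functions. Integrating by parts twice in \eqref{eq:div} gives
\begin{equation}\label{eq:weak}
\frac{\rm d}{{\rm d}t}\int\varphi f\dd v=\int\big(A[f]:\nabla^2\varphi+2b[f]\cdot\nabla\varphi\big)f\dd v
\end{equation}
for all $\varphi\in W^{2,\infty}_{loc}$ whose second derivatives grow at most polynomially. The choices $\varphi=1,v,|v|^2$ give the conservation laws.

\begin{lemma}\label{lem:povzner}
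Let $g\in W^{2,\infty}_{loc}([0,\infty))$, with $g''$ of polynomial growth, and set $q=g'+1$. Then
\[
\frac{\rm d}{{\rm d}t}\int g(E)f\dd v=\D(g,f):=-2(d-1)\D_1+4\D_2,
\]
where
\[
\D_1=\iint_{E<E_*}\big(q(E_*)-q(E)\big)(E_*-E)\,\alpha ff_*\dd v\dd w,\qquad
\D_2=\iint g''(E)\,|v\wedge w|^2\,\alpha ff_*\dd v\dd w.
\]
\end{lemma}

\begin{proof}
For $\varphi=g(|v|^2)$ we have $\nabla\varphi=2g'v$ and $\nabla^2\varphi=2g'\,{\rm Id}+4g''v\otimes v$. Let $z=v-w$. Then
\[
{\rm tr}\,a(z)=(d-1)\alpha|z|^2,\qquad a(z)v\cdot v=\alpha|v\wedge w|^2,\qquad |z|^2-2z\cdot v=E_*-E.
\]
Hence the right-hand side of \eqref{eq:weak} equals
\[
\iint\Big[2(d-1)g'(E)(E_*-E)+4g''(E)|v\wedge w|^2\Big]\alpha ff_*\dd v\dd w.
\]
It remains to exchange $v$ and $w$ in the first term on the set $\{E>E_*\}$.
\end{proof}

In the rest of this section, $\alpha(r)=r^\gamma$ with $-d<\gamma\le-2$.

\begin{lemma}\label{lem:coeff}
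Let $|\gamma|<\lambda\le d$ and $f\ge0$. Then
\[
\norm{A[f]}_{L^\infty}+\norm{b[f]}_{L^\infty}+\norm{c[f]}_{L^\infty}\le C(d,\gamma,\lambda)\big(\norm f_{L^1}+\norm f_{\M^\lambda}\big).
\]
If $f$ has mass one and $\norm f_{\M^\lambda}+\int\brak v^2f\le K$, then $A[f]\ge c_0\brak v^\gamma\,{\rm Id}$, where $c_0=c_0(d,\gamma,\lambda,K)>0$.
\end{lemma}

\begin{proof}
All three kernels are bounded by $C(1+|z|^\gamma)$, and
\[
\int|v-w|^\gamma f(w)\dd w\le\norm f_{L^1}+|\gamma|\int_0^1r^{\gamma-1}f(B_r(v))\dd r.
\]
This gives the upper bounds. For a unit vector $\omega$ we have
\[
A[f](v)\omega\cdot\omega=\int|v-w|^\gamma\,{\rm dist}(w,v+\R\omega)^2f(w)\dd w.
\]
With $\rho^2=2K$ we have $f(B_\rho)\ge1/2$. For $r\le1$, the points of $B_\rho$ within distance $r$ of a line can be covered by $C\rho/r$ balls of radius $2r$. They carry mass at most $CK\rho r^{\lambda-1}$, which is at most $1/4$ when $r$ is small. For such $r$ we get $A[f]\ge\frac14r^2(\rho+|v|)^\gamma\,{\rm Id}$.
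\end{proof}

The local theory is standard in nature. We include a proof because the usual references are written for $d=3$. It relies on Oleinik's inequality \cite[Lemma 3.2.3]{SV}: if $A$ is a $C^2$ field of non-negative symmetric matrices on $\R^d$, then for every symmetric matrix $S$,
\begin{equation}\label{eq:oleinik}
|\partial_jA:S|^2\le C(d)\,\norm{\nabla^2A}_{L^\infty}\,{\rm tr}(SAS).
\end{equation}

\begin{proposition}\label{prop:local}
For every non-negative $f_{in}\in\Sch$ there are $T^*\in(0,\infty]$ and a unique maximal non-negative solution $f\in C^1([0,T^*);\Sch)$ of \eqref{eq:landau} with $f(0)=f_{in}$. If $T^*<\infty$, then $\norm{A[f]}_{L^\infty}+\norm{c[f]}_{L^\infty}$ is unbounded on $[0,T^*)$.
\end{proposition}

\begin{proof}
Set $\norm f_{i,l}=\max_{j\le i}\norm{\brak v^l\nabla^jf}_{L^\infty}$ and $\norm f_i=\norm f_{i,d+1}$. The kernels $a$, $\nabla a$, $\nabla^2a$ and $|z|^\gamma$ are locally integrable and bounded at infinity. Therefore
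\[
\norm{A[u]}_{C^{i+2}}+\norm{c[u]}_{C^i}\le C\norm u_i.
\]
Given a non-negative $u\in C([0,T];\Sch)$, consider the linear problem
\[
\partial_tf=A[u]:\nabla^2f+c[u]f,\qquad f(0)=f_{in}.
\]
We claim that it has a unique solution $f\in C^1([0,T];\Sch)$, that $f\ge0$, and that for $l\ge0$ and $i\ge1$,
\begin{align}
\norm{f(t)}_{0,l}&\le\norm{f_{in}}_{0,l}\exp\Big(C\int_0^t\norm{A[u]}_{L^\infty}+\norm{c[u]}_{L^\infty}\dd s\Big),\label{eq:lin0}\\
\norm{f(t)}_{i,l}&\le C\norm{f_{in}}_{i,l}+C\int_0^t\norm u_0\norm f_{i,l}+\norm u_i\norm f_{0,l}+\norm u_{i-1}\norm f_{i-1,l}\dd s.\label{eq:lin1}
\end{align}
It suffices to prove these as a priori estimates. Indeed, we may solve the uniformly parabolic problem with $A[u]+\varepsilon\,{\rm Id}$ and then let $\varepsilon\to0$.

Positivity, uniqueness and \eqref{eq:lin0} follow from the maximum principle applied to $\brak v^lf$. For \eqref{eq:lin1}, write $A=A[u]$ and $U=|\nabla^if|^2=\sum_\mu|\partial^\mu f|^2$, and compute $(\partial_t-A:\nabla^2)U$. The result contains the good term $-2\sum_\mu A\nabla\partial^\mu f\cdot\nabla\partial^\mu f$. The commutator terms with exactly one derivative on $A$ have the form $\partial^\mu f\,\partial_jA:\nabla^2\partial^{\mu'}f$ with $|\mu'|=i-1$. By \eqref{eq:oleinik} they are absorbed by the good term, at the cost of $C\norm u_0U$. Every other term is bounded by $C\sqrt U\brak v^{-l}$ times the integrand in \eqref{eq:lin1}. Multiplying $U$ by $\brak v^{2l}$ creates only a drift term and a term bounded by $C\norm A_{L^\infty}\brak v^{2l}U$. The maximum principle now gives \eqref{eq:lin1}.

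Let $f^0=f_{in}$, and let $f^{\nu+1}$ solve the linear problem with $u=f^\nu$. By \eqref{eq:lin0}, there is $T>0$ depending only on $\norm{f_{in}}_0$ such that $\norm{f^\nu}_0\le2\norm{f_{in}}_0$ on $[0,T]$ for all $\nu$. Estimate \eqref{eq:lin1} is linear in the norms of top order. So induction on $i$ and Gr\"onwall's lemma bound each $\norm{f^\nu}_{i,l}$ on $[0,T]$, uniformly in $\nu$.

The difference $f^{\nu+1}-f^\nu$ solves the linear equation with $u=f^\nu$, with zero initial datum, and with source
\[
A[f^\nu-f^{\nu-1}]:\nabla^2f^\nu+c[f^\nu-f^{\nu-1}]f^\nu.
\]
Thus $\norm{(f^{\nu+1}-f^\nu)(t)}_0\le C\int_0^t\norm{f^\nu-f^{\nu-1}}_0\dd s$. The sequence converges in this norm, and by interpolation in $C([0,T];\Sch)$. Its limit is a solution, and the same difference estimate gives uniqueness.

Finally, suppose that $T^*<\infty$ and that $A[f]$ and $c[f]$ are bounded on $[0,T^*)$. Then $\norm{f(t)}_0$ is bounded by \eqref{eq:lin0}, and the solution extends past $T^*$. This contradicts maximality.
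\end{proof}

\section{Propagation of Morrey norms}\label{sec:morrey}

In this section we prove Theorem \ref{thm:morrey}. We assume \eqref{eq:kernel} and $n\ge2k^2$, so that $n\ge8$. The constants $C$ and $c_1$ depend only on $\Lambda$. In particular they are independent of $d$, $k$, $n$, and the index $j$ below. We write
\[
\bar\alpha(v)=\alpha(\brak v).
\]
Since $(1+1/n)^k\le e$, assumption \eqref{eq:kernel} implies
\begin{equation}\label{eq:compare}
\alpha(s)\le e\Lambda\,\alpha(r)\qquad\text{whenever }r\le(1+1/n)s.
\end{equation}

\step{Step 1: Two-sided bounds on the collision frequency}

A Morrey bound with a large exponent forces most pairs of velocities to be almost orthogonal. This allows us to compare collision rates without losing factors such as $2^k$.

\begin{lemma}\label{lem:rates}
Let $f\ge0$ satisfy $\norm f_{\M^{2n}}\le4$.
\begin{enumerate}
\item For all $\rho\ge1$ and $w\in\R^d$,
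\begin{equation}\label{eq:upper}
\int_{B_\rho}\alpha(|v-w|)^2f(v)\dd v\le C\rho^{2n}\,\bar\alpha(w)^2.
\end{equation}
\item Let $\mathcal C=\{E\le1-\frac1{32n}\}$. If $\int(1-E)_+f\dd v\ge\frac1{4n}$, then for all $w\in\R^d$,
\begin{equation}\label{eq:lower}
\int_{\mathcal C}\alpha(|v-w|)f(v)\dd v\ge c_1\bar\alpha(w).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S=\rho^2+|w|^2$ and $0<s<1$. We claim that the set
\[
\Omega_s=\{v\in B_\rho:\ |v-w|^2\le(1-s)S\}
\]
lies in a ball of radius $\rho\sqrt{1-s^2}$. For $v\in\Omega_s$ and $\theta\in[0,1]$,
\[
|v-\theta w|^2=(1-\theta)|v|^2+\theta|v-w|^2-\theta(1-\theta)|w|^2\le\rho^2-\theta sS+\theta^2|w|^2.
\]
If $|w|\ge s\rho$, take $\theta=s\rho/|w|$ and use $S\ge2\rho|w|$. The right-hand side is then at most $(1-s^2)\rho^2$. If $|w|<s\rho$, take $\theta=1$ and use $(1-s)S\le(1-s)(1+s^2)\rho^2\le(1-s^2)\rho^2$. This proves the claim, and so $f(\Omega_s)\le4\rho^{2n}(1-s^2)^n$.

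Since $n-k-1\ge k^2$, we have
\[
(1-s)^{-k-1}(1-s^2)^n=(1+s)^{k+1}(1-s^2)^{n-k-1}\le2e^{ks-k^2s^2}.
\]
The layer cake formula therefore gives
\[
\int_{B_\rho}\max\Big\{1,\frac S{|v-w|^2}\Big\}^kf\dd v=f(B_\rho)+k\int_0^1\frac{f(\Omega_s)}{(1-s)^{k+1}}\dd s\le4\rho^{2n}\Big(1+2\int_0^\infty e^{y-y^2}\dd y\Big).
\]
By \eqref{eq:kernel},
\[
\alpha(|v-w|)^2\le\Lambda^2\alpha(\sqrt S)^2\max\Big\{1,\frac S{|v-w|^2}\Big\}^k,\qquad\alpha(\sqrt S)\le\Lambda\bar\alpha(w).
\]
Combining these inequalities proves \eqref{eq:upper}.

(2) We have
\[
(1-E)_+\le\Big(1-\frac5n-E\Big)_++\frac5n\one_{\mathcal C}+\frac1{32n}\one_{\{E\le1\}}.
\]
The integral of the first term against $f$ is $\int_0^{1-5/n}f(\{E\le y\})\dd y\le4e^{-5}/n\le1/(16n)$. The integral of the last term is at most $1/(8n)$. Hence $f(\mathcal C)\ge1/80$.

Let $\tau=\sqrt{7/n}<1$, and write $w=|w|\omega$ with $|\omega|=1$. The cap $\{|v|\le1,\ v\cdot\omega\le-\tau\}$ lies in the ball of center $-\tau\omega$ and radius $\sqrt{1-\tau^2}$. Its mass is therefore at most $4e^{-7}\le1/160$. The rest of $\mathcal C$ has mass at least $1/160$, and there
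\[
|v-w|^2\le1+|w|^2+2\tau|w|\le(1+\tau)\brak w^2.
\]
On this set, \eqref{eq:kernel} and $k\tau/2\le1$ give $\bar\alpha(w)\le e\Lambda\,\alpha(|v-w|)$. So \eqref{eq:lower} holds with $c_1=(160e\Lambda)^{-1}$.
\end{proof}

\step{Step 2: Test functions and barriers}

Let $\delta\in(0,1]$ be a parameter, to be fixed in Step 3 in terms of $\Lambda$ only. For integers $j\ge0$, set
\[
L_j=\Big(1+\frac1n\Big)^j,\qquad h_j=L_{j+1}-L_j=\frac{L_j}n,\qquad\beta_j=\frac{1+\delta e^{-3j}}{2n},\qquad\sigma=\frac\delta{100n}.
\]
Note that $L_j^n\le e^j$ and $\frac1{2n}<\beta_j\le\frac1n$.

The first test function is a convex smoothing of $(1-E)_+$:
\[
g_0(E)=\begin{cases}1-E,&E\le1-\sigma,\\[2pt](1+\sigma-E)^2/(4\sigma),&|E-1|\le\sigma,\\[2pt]0,&E\ge1+\sigma.\end{cases}
\]
The others are truncations of $1-E$. Let $\chi(s)=(1-s)^2(1+2s)$ on $[0,1]$, extended by $1$ for $s<0$ and by $0$ for $s>1$, and define
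\[
g_j(E)=(1-E)\,\chi\Big(\frac{E-L_j}{h_j}\Big),\qquad j\ge1.
\]
Each $g_j$ belongs to $W^{2,\infty}$ and vanishes for $E\ge L_{j+1}$. Moreover,
\begin{equation}\label{eq:order}
(1+\sigma-E)_+\ge g_0\ge(1-E)_+\ge g_1\ge g_2\ge\dots\ge1-E.
\end{equation}
The core of the proof is the following statement, which does not involve time.

\begin{proposition}\label{prop:touch}
There are $\delta=\delta(\Lambda)$ and $C_1(\Lambda)\ge1$ such that the following holds when $d\ge C_1(\Lambda)n^2$. Let $f\in\Sch$ be non-negative with $\norm f_{\M^{2n}}\le4$. Suppose that, for some $j\ge0$,
\begin{equation}\label{eq:touch}
\int g_i(E)f\dd v\le\beta_i\quad\text{for all }i\ge0,\qquad\int g_j(E)f\dd v=\beta_j.
\end{equation}
Then $\D(g_j,f)<0$.
\end{proposition}

We prove this in Steps 3 and 4. In both steps we use
\begin{equation}\label{eq:eleven}
f(\{E\le L_1\})\le4L_1^n\le11.
\end{equation}
We also note that \eqref{eq:lower} is available. If $j\ge1$, then $\int(1-E)_+f\ge\beta_j$ by \eqref{eq:order}. If $j=0$, then $g_0\le(1-E)_++\sigma\one_{\{E\le L_1\}}$ gives $\int(1-E)_+f\ge\beta_0-11\sigma$. In both cases $\int(1-E)_+f\ge\frac1{4n}$.

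\step{Step 3: Contact at an index $j\ge1$}

Write $g=g_j$, $h=h_j$, $s=(E-L_j)/h$ and $\chi=\chi(s)$. Define
\[
Z=\{L_j\le E\le L_{j+1}\},\qquad I=\{E<L_j+h/2\},\qquad O=\{E\ge L_j+h/2\}.
\]
The function $q=g'+1$ vanishes for $E\le L_j$ and equals $1$ for $E\ge L_{j+1}$. On $Z$,
\[
q=1-\chi+6s(1-s)\frac{E-1}h,\qquad g''=\frac{12s(1-s)}h+(6-12s)\frac{E-1}{h^2}.
\]
We record three consequences.
\begin{enumerate}
\item[(a)] We have $q\ge1-\chi$ everywhere. Also, $q$ is non-decreasing on $[0,L_j+h/2]$, and $q\ge1/2$ on $O$.
\item[(b)] On $Z$ we have $q-(1-\chi)\le6(E-1)\sqrt\chi/h$, because $1-s\le\sqrt\chi$.
\item[(c)] On $Z$ we have $g''\le24(E-1)\sqrt\chi/h^2$. To see this, note that $h\le2(E-1)$. For $s\le1/2$ use $\chi\ge1/2$, and for $s\ge1/2$ drop the second term of $g''$. Since $E\le2nh$ on $Z$, it follows that
\[
E\,(g'')_+\le\frac{48n}h(E-1)\sqrt\chi\,\one_Z\qquad\text{almost everywhere.}
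\]
\end{enumerate}
Every term of $\D$ will be compared with
\[
\G=\int q(E)(E-1)\,\bar\alpha f\dd v,
\]
whose integrand is non-negative. By (a),
\begin{equation}\label{eq:outer}
\int_O(E-1)\,\bar\alpha f\dd v\le2\G.
\end{equation}

\emph{The indices below $j$.} Let $1\le i\le j$. The function $g_{i-1}-g_j$ is non-negative, and it equals $(E-1)\chi$ for $E\ge L_i$. Hence \eqref{eq:touch} gives
\begin{equation}\label{eq:below}
\int_{\{E\ge L_i\}}(E-1)\chi f\dd v\le\beta_{i-1}-\beta_j\le\frac{\delta e^{-3(i-1)}}{2n}.
\end{equation}
We draw two conclusions from this. The first concerns
\[
T(w)=\int_Z(E-1)\sqrt\chi\;\alpha(|v-w|)f(v)\dd v.
\]
On $Z$ we have $E-1\le L_{j+1}-1\le(j+1)h$, and also $1/n\le h$. We apply the Cauchy--Schwarz inequality, then \eqref{eq:below} with $i=j$, and \eqref{eq:upper} with $\rho^2=L_{j+1}$. This gives
\begin{equation}\label{eq:T}
T(w)\le C\big(\delta e^{-3j}h\big)^{1/2}\big((j+1)h\,e^{j+1}\big)^{1/2}\bar\alpha(w)\le C\sqrt\delta\;h\,\bar\alpha(w).
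\end{equation}

For the second conclusion, split $I$ into $S_0=\{E<L_1\}$ and the shells $S_i=I\cap\{L_i\le E<L_{i+1}\}$, $1\le i\le j$. On these shells $(E-1)\chi\ge1/(2n)$. So \eqref{eq:below} and \eqref{eq:eleven} give $f(S_i)\le Ce^{-3i}$ for $0\le i\le j$. We apply the Cauchy--Schwarz inequality and \eqref{eq:upper} on each $S_i$, and use $L_{i+1}\le e^{(i+1)/8}$. For every $v$ we obtain
\begin{equation}\label{eq:inner}
\int_IE_*\,\alpha(|v-w|)f(w)\dd w\le C\sum_{i\ge0}e^{(i+1)/8}e^{-3i/2}e^{(i+1)/2}\,\bar\alpha(v)\le C\bar\alpha(v).
\end{equation}

\emph{The index $j+1$.} Let $\alpha_j=\alpha(\sqrt{1+L_j})$. By \eqref{eq:compare}, we have $\alpha_j/C\le\bar\alpha\le C\alpha_j$ on $\{L_j\le E\le L_{j+2}\}$. The function $g_j-g_{j+1}$ is supported in this set, and by \eqref{eq:order} and (a),
\[
g_j-g_{j+1}\le g_j-(1-E)=(E-1)(1-\chi)\le(E-1)q.
\]
Therefore \eqref{eq:touch} gives
\begin{equation}\label{eq:above}
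\alpha_j(\beta_j-\beta_{j+1})\le\alpha_j\int(g_j-g_{j+1})f\dd v\le C\G.
\end{equation}
In particular $\G>0$. We now use $1\le\chi+q$, the first inequality of \eqref{eq:below} with $i=j$, and the identity $\beta_{j-1}-\beta_j=e^3(\beta_j-\beta_{j+1})$. Together with \eqref{eq:above} they yield
\begin{equation}\label{eq:zone}
\int_Z(E-1)\,\bar\alpha f\dd v\le C\alpha_j(\beta_{j-1}-\beta_j)+\G\le C\G.
\end{equation}

\emph{The drift term.} For $v\in\mathcal C$ we have $q(E)=0$ and $E_*-E\ge E_*-1$. By \eqref{eq:lower}, the pairs with $v\in\mathcal C$ contribute at least $c_1\G$ to $\D_1$.

Any other pair with $E<E_*$ contributes negatively only if $q(E)>q(E_*)$. By (a), this forces $v\in Z$ and $w\in O$. For such a pair, (a) and the monotonicity of $\chi$ give $q(E_*)\ge1-\chi(s)$, where $s$ corresponds to $E$. So by (b),
\[
\big(q(E)-q(E_*)\big)(E_*-E)\le\frac6h(E-1)\sqrt\chi\,(E_*-1).
\]
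Using \eqref{eq:T} and \eqref{eq:outer}, we find
\[
\D_1\ge c_1\G-\frac6h\int_O(E_*-1)T(w)f(w)\dd w\ge\big(c_1-C\sqrt\delta\big)\G.
\]
The constants $c_1$ and $C$ here do not depend on $\delta$. We fix $\delta=\delta(\Lambda)$ so that $C\sqrt\delta\le c_1/2$. Then $\D_1\ge c_1\G/2$.

\emph{The diffusion term.} We use $|v\wedge w|^2\le EE_*$ and (c), and we split according to whether $w\in O$ or $w\in I$:
\[
\D_2\le\frac{48n}h\int_OE_*T(w)f(w)\dd w+\frac{48n}h\int_Z(E-1)f(v)\Big(\int_IE_*\,\alpha f(w)\dd w\Big)\dd v.
\]
On $O$ we have $E_*\le(n+1)(E_*-1)$. So the first term is at most $Cn^2\G$, by \eqref{eq:T} and \eqref{eq:outer}. Since $1/h\le n$, the second term is at most $Cn^2\G$, by \eqref{eq:inner} and \eqref{eq:zone}. Altogether,
\begin{equation}\label{eq:final}
\D(g_j,f)\le\big(-c_1(d-1)+Cn^2\big)\G.
\end{equation}
This is negative when $d\ge C_1(\Lambda)n^2$ with $C_1(\Lambda)$ large.

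\step{Step 4: Contact at the index $j=0$}

Now $q=g_0'+1$ is non-decreasing, so every pair contributes non-negatively to $\D_1$. Moreover $q=0$ on $\mathcal C$, and $q=1$ for $E\ge1+\sigma$. By \eqref{eq:lower},
\[
\D_1\ge c_1\G,\qquad\text{where now}\qquad\G=\int_{\{E\ge1+\sigma\}}(E-1)\,\bar\alpha f\dd v.
\]
To bound $\G$ from below, note that
\[
g_0-g_1\le\sigma\one_{\{E\le L_1\}}+(E-1)\one_{\{1+\sigma\le E\le L_2\}}.
\]
By \eqref{eq:touch} and \eqref{eq:eleven},
\[
\int_{\{1+\sigma\le E\le L_2\}}(E-1)f\dd v\ge\beta_0-\beta_1-11\sigma\ge\frac\delta{4n}\ge\sigma.
\]
By \eqref{eq:compare}, $\bar\alpha$ is comparable to $\alpha(\sqrt2)$ on $\{1-\sigma\le E\le L_2\}$. Hence
\begin{equation}\label{eq:G0}
0<\sigma\,\alpha(\sqrt2)\le C\G.
\end{equation}

Since $g_0''=(2\sigma)^{-1}\one_{\{|E-1|\le\sigma\}}$, we have
\[
\D_2\le\frac1\sigma\iint_{\{|E-1|\le\sigma\}}E_*\,\alpha ff_*\dd v\dd w.
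\]
The Cauchy--Schwarz inequality, \eqref{eq:upper} and \eqref{eq:eleven} give
\begin{equation}\label{eq:ball}
\int_{\{|x|^2\le L_1\}}\alpha(|x-y|)f(x)\dd x\le C\bar\alpha(y)\qquad\text{for all }y\in\R^d.
\end{equation}
Where $E_*\ge1+\sigma$, we integrate first in $v$ using \eqref{eq:ball}, and we use $E_*\le2(E_*-1)/\sigma$. This part of $\D_2$ is at most $C\sigma^{-2}\G$. Where $E_*<1+\sigma$, we integrate first in $w$ using \eqref{eq:ball}. This part is at most
\[
\frac C\sigma\int_{\{|E-1|\le\sigma\}}\bar\alpha f\dd v\le\frac C\sigma\,\alpha(\sqrt2)\le\frac C{\sigma^2}\G,
\]
by \eqref{eq:eleven} and \eqref{eq:G0}. As $\sigma=\delta/(100n)$ and $\delta$ depends only on $\Lambda$, we obtain \eqref{eq:final} again. This proves Proposition \ref{prop:touch}.

\step{Step 5: The first contact argument}

Let $f$ be as in Theorem \ref{thm:morrey}. Set $K=\norm{f(0)}_{\M^{2n}}$, fix $N>4K$, and define
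\[
\Phi_j(t,x,R)=\int g_j\Big(\frac{|v-x|^2}{R^2}\Big)f(t,v)\dd v.
\]
We will show that
\begin{equation}\label{eq:barrier}
\Phi_j(t,x,R)\le N\beta_jR^{2n}\qquad\text{for all }j\ge0,\ x\in\R^d,\ R>0,
\end{equation}
at every time $t\in[0,T]$. We have $g_0\ge\frac1n\one_{\{E\le1-1/n\}}$, $\beta_0\le\frac1n$ and $(1-\frac1n)^{-n}\le4$. Hence, at any given time,
\begin{equation}\label{eq:implies}
\eqref{eq:barrier}\quad\Longrightarrow\quad\norm{f(t)}_{\M^{2n}}\le4N.
\end{equation}
The theorem then follows by letting $N\to4K$.

At time zero, \eqref{eq:order} gives
\begin{equation}\label{eq:initial}
\Phi_j(0,x,R)\le\int_0^{1+\sigma}f\big(0,B_{R\sqrt y}(x)\big)\dd y\le\frac{(1+\sigma)^{n+1}}{n+1}KR^{2n}\le\frac{2K}nR^{2n},
\end{equation}
and $2K/n<N/(2n)<N\beta_j$.

Let $\mathcal K$ be the set of $(t,j,x,R)$ with $t\in[0,T]$ and $\Phi_j(t,x,R)\ge N\beta_jR^{2n}$. We claim that $\mathcal K$ is compact. On $\mathcal K$,
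\[
\frac N{2n}R^{2n}\le f(t,B_{2R}(x))\le\min\big\{\norm f_{L^1},\ |B_{2R}|\,\norm f_{L^\infty}\big\}.
\]
Since $2n<d$, the radius $R$ stays in a compact subset of $(0,\infty)$. Then $x$ is bounded, because $f$ decays uniformly on $[0,T]$. For such $x$ and $R$, the bound $|g_j-(1-E)|\le E\one_{\{E\ge L_j\}}$ shows that, as $j\to\infty$,
\[
\Phi_j(t,x,R)\longrightarrow\int\Big(1-\frac{|v-x|^2}{R^2}\Big)f(t,v)\dd v
\]
uniformly in $(t,x,R)$. By the conservation laws, the limit does not depend on $t$. By \eqref{eq:initial}, it is at most $2KR^{2n}/n$. So $j$ is bounded on $\mathcal K$. As $\mathcal K$ is closed, the claim follows.

Suppose that $\mathcal K$ is not empty, and choose $(t,j,x,R)\in\mathcal K$ with $t$ minimal. Then $t>0$ by \eqref{eq:initial}. At time $t$, all the inequalities \eqref{eq:barrier} hold by continuity, and there is equality at $(j,x,R)$. Therefore $\partial_t\Phi_j(t,x,R)\ge0$. Set
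\[
\tilde f(v)=N^{-1}R^{d-2n}f(t,x+Rv),\qquad\tilde\alpha(r)=\alpha(Rr).
\]
The kernel $\tilde\alpha$ satisfies \eqref{eq:kernel} with the same $k$ and $\Lambda$. The function $\tilde f$ satisfies \eqref{eq:touch}, and $\norm{\tilde f}_{\M^{2n}}\le4$ by \eqref{eq:implies}. Lemma \ref{lem:povzner}, a change of variables and Proposition \ref{prop:touch} give
\[
\partial_t\Phi_j(t,x,R)=N^2R^{4n}\,\D(g_j,\tilde f)<0,
\]
where $\D$ is formed with $\tilde\alpha$. This is a contradiction. Hence $\mathcal K$ is empty, and Theorem \ref{thm:morrey} is proved. \qed

\section{Quantitative Smoothing}\label{sec:smoothing}

A Morrey bound makes the reaction coefficient bounded, but the diffusion still degenerates at large velocities. We compensate for this with moments inside a De Giorgi iteration \cite{DeGiorgi}. This follows the scheme used for the Landau--Coulomb equation in \cite{GL}.

\begin{proposition}\label{prop:smoothing}
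Let $\alpha(r)=r^\gamma$ with $\gamma\le-2$, let $|\gamma|<\lambda\le d$, and set $m=|\gamma|d$. Let $f\in C^1([0,T];\Sch)$ be a non-negative solution of mass one such that
\[
\sup_{0\le t\le T}\norm{f(t)}_{\M^\lambda}+\int\brak v^mf(0,v)\dd v\le K.
\]
Then $\norm{f(t)}_{L^\infty}\le C(t^{-d/2}+t^{m/4})$ for $0<t\le T$, where $C=C(d,\gamma,\lambda,K)$.
\end{proposition}

In this section, constants may depend on $d$, $\gamma$, $\lambda$ and $K$. By the conservation laws, both parts of Lemma \ref{lem:coeff} hold uniformly in time.

\step{Step 1: Moments}

Apply Lemma \ref{lem:povzner} to the convex function $g(E)=(1+E)^{m/2}$, for which $\D_1\ge0$. We use $|v\wedge w|^2\le E|v-w|^2$, and the bound on $\int|v-w|^{\gamma+2}f(w)\dd w$ from the proof of Lemma \ref{lem:coeff}. This gives
\[
\frac{\rm d}{{\rm d}t}\int\brak v^mf\dd v\le C\int\brak v^{m-2}f\dd v\le C\Big(\int\brak v^mf\dd v\Big)^{1-2/m}.
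\]
We now fix $t\in(0,T]$ and set $\tau=\min\{t,1\}$. By the last inequality,
\begin{equation}\label{eq:moment}
M:=\sup_{0\le s\le t}\int\brak v^mf(s,v)\dd v\le C(1+t^{m/2}).
\end{equation}

\step{Step 2: A weighted Nash inequality and the energy estimate}

Let $\theta=d/(d+2)$ and $\norm u_*^2=\int\big(\brak v^\gamma|\nabla u|^2+u^2\big)\dd v$. On each cube $Q$ of the unit lattice, the Gagliardo--Nirenberg inequality reads
\[
\int_Qu^2\le C\Big(\int_Q|\nabla u|^2+u^2\Big)^\theta\Big(\int_Q|u|\Big)^{2(1-\theta)}.
\]
The weight $\brak v$ is comparable to a constant on each cube, and $|\gamma|\theta=2(1-\theta)\cdot m/4$. Summing over the cubes with H\"older's inequality gives
\[
\int u^2\dd v\le C\norm u_*^{2\theta}\Big(\int\brak v^{m/4}|u|\dd v\Big)^{4/(d+2)}.
\]
If $0\le u\le f(s)$ for some $s\le t$, then H\"older's inequality and \eqref{eq:moment} yield
\begin{equation}\label{eq:nash}
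\int u^2\dd v\le C\norm u_*^{2\theta}\,M^{1/(d+2)}\Big(\int u\dd v\Big)^{3/(d+2)}.
\end{equation}

For $\ell\ge0$, let $f_\ell=(f-\ell)_+$. We test \eqref{eq:div} with $f_\ell$, and use $f\nabla f_\ell=\nabla(f_\ell^2/2+\ell f_\ell)$ and $\nabla\cdot b[f]=-c[f]$. By Lemma \ref{lem:coeff},
\begin{equation}\label{eq:energy}
\frac{\rm d}{{\rm d}s}\int f_\ell^2\dd v+c_0\norm{f_\ell}_*^2\le C\int\big(f_\ell^2+\ell f_\ell\big)\dd v.
\end{equation}
Take $\ell=0$. Then \eqref{eq:nash} and \eqref{eq:energy} show that $y(s)=\int f(s)^2$ satisfies
\[
y'\le Cy-C^{-1}M^{-1/d}y^{1+2/d}.
\]
Integrating from $t-\tau$, we obtain
\begin{equation}\label{eq:L2}
y(s)\le CM^{1/2}\tau^{-d/2}\qquad\text{for }t-\tau/2\le s\le t.
\end{equation}

\step{Step 3: De Giorgi iteration}

For $L>0$ and $i\ge0$, set
\[
\ell_i=L(1-2^{-i}),\qquad t_i=t-2^{-i-1}\tau,\qquad U_i=\sup_{t_i\le s\le t}\int f_{\ell_i}^2\dd v+\int_{t_i}^t\norm{f_{\ell_i}}_*^2\dd s.
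\]
By \eqref{eq:energy} and \eqref{eq:L2}, we have $U_0\le CM^{1/2}\tau^{-d/2}$. With $\ell'=(\ell_i+\ell_{i+1})/2$,
\[
f_{\ell_{i+1}}\le2^{i+2}L^{-1}f_{\ell'}^2,\qquad f_{\ell'}\le2^{i+2}L^{-1}f_{\ell_i}^2.
\]
Integrate \eqref{eq:energy} at the level $\ell_{i+1}$, and average the starting time over $[t_i,t_{i+1}]$. Then apply \eqref{eq:nash} to $u=f_{\ell'}$, together with H\"older's inequality in time. This gives
\begin{align*}
U_{i+1}\le\frac{C2^i}\tau\int_{t_i}^t\int f_{\ell'}^2\dd v\dd s
&\le C2^i\tau^{-\theta}U_i^\theta M^{\frac1{d+2}}\Big(\frac{2^iU_i}L\Big)^{\frac3{d+2}}\\
&\le C4^i\Big(\frac M{\tau^dL^3}\Big)^{\frac1{d+2}}U_i^{1+\frac1{d+2}}.
\end{align*}
By induction, $U_i\le4^{-(d+2)i}U_0$, provided that $M\tau^{-d}L^{-3}U_0$ is smaller than a constant. This condition holds for $L=CM^{1/2}\tau^{-d/2}$ with $C$ large. Hence $f(t)\le L$, and \eqref{eq:moment} completes the proof of Proposition \ref{prop:smoothing}. \qed

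\section{Global existence}\label{sec:global}

\subsection{Proof of Theorem \ref{thm:main}}
The kernel $r^\gamma$ satisfies \eqref{eq:kernel} with $k=|\gamma|$ and $\Lambda=1$. Take $n=2\gamma^2$ and $C_0=4C_1(1)$. Then $d\ge C_1(1)n^2$ and $|\gamma|<2n<d$.

Let $f$ be the maximal solution given by Proposition \ref{prop:local}. By Theorem \ref{thm:morrey}, estimate \eqref{eq:main1} holds on $[0,T^*)$. By Lemma \ref{lem:coeff} and the conservation of mass, $A[f]$ and $c[f]$ are bounded on $[0,T^*)\times\R^d$. Hence $T^*=\infty$. Estimate \eqref{eq:main2} follows from Proposition \ref{prop:smoothing} with $\lambda=4\gamma^2$. \qed

\subsection{Proof of Corollary \ref{cor:rough}}
Restrict $\mu$ to $B_{1/\varepsilon}$, normalize it to have mass one, and mollify it at scale $\varepsilon$. This gives non-negative data $f_{in}^\varepsilon\in C_c^\infty$ which converge weakly to $\mu$. For small $\varepsilon$, their Morrey norms and their moments of order $|\gamma|d$ are uniformly bounded. Let $f^\varepsilon$ be the solutions from Theorem \ref{thm:main}. They satisfy \eqref{eq:main1}, \eqref{eq:main2} and \eqref{eq:moment} uniformly in $\varepsilon$.

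Fix $0<t_0<T$. On $[t_0,T]$, the functions $f^\varepsilon$ are bounded in $L^1\cap L^\infty$. Since $|\gamma|+1<d$, the coefficients $A[f^\varepsilon]$ and $c[f^\varepsilon]$ are uniformly bounded and uniformly Lipschitz in $v$. By Lemma \ref{lem:coeff}, the matrices $A[f^\varepsilon]$ are locally uniformly elliptic.

We use the interior Schauder estimate of \cite{Brandt}. It states that a bounded solution of a uniformly parabolic equation in non-divergence form, with coefficients and source bounded in $L^\infty_tC_v^{1/2}$, is bounded in $L^\infty_tC_v^{2,1/2}$ on smaller cylinders. To iterate it, we argue as in \cite{GL}. Each convolution kernel is the sum of a compactly supported integrable function and a smooth function with bounded derivatives. So any local bound on $f^\varepsilon$ in $L^\infty_tC_v^{i,1/2}$ passes to the coefficients. Differentiating the equation repeatedly, we find that all $v$-derivatives of $f^\varepsilon$ are locally bounded on $(0,\infty)\times\R^d$, uniformly in $\varepsilon$. By the equation, they are also locally uniformly Lipschitz in $t$.

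Along a subsequence, $f^\varepsilon$ and all its $v$-derivatives converge locally uniformly on $(0,\infty)\times\R^d$. Call the limit $f$. The $L^\infty$ and moment bounds imply that $A[f^\varepsilon]\to A[f]$ and $c[f^\varepsilon]\to c[f]$ locally uniformly, and that $f(t)$ has mass one. Thus $f$ is a classical solution of \eqref{eq:nondiv}, and it satisfies \eqref{eq:main2}.

Finally, \eqref{eq:weak} and Lemma \ref{lem:coeff} give, for $\varphi\in C_c^\infty(\R^d)$,
\[
\Big|\int\varphi f^\varepsilon(t)\dd v-\int\varphi f_{in}^\varepsilon\dd v\Big|\le Ct\,\norm\varphi_{C^2},
\]
with $C$ independent of $\varepsilon$. Letting $\varepsilon\to0$ and then $t\to0^+$ shows that $f(t)$ converges weakly to $\mu$. \qed

\end{document}
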